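# Universal self-similar gelation and the scaling hypothesis for non-solvable coagulation kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scaling hypothesis for Smoluchowski's coagulation equation with the gelling kernel $x^\lambda y+xy^\lambda$ and with the sum kernel $x^\lambda+y^\lambda$, for every $\lambda\in(0,1)$. In each case there is a unique self-similar profile, and it attracts all solutions whose initial data satisfy a moment condition. For the gelling kernel, of degree $\gamma=1+\lambda$, the critical exponents exist and do not depend on the data. The cluster-size exponent satisfies $2<\tau<(\gamma+3)/2$, so the classical prediction $\tau=(\gamma+3)/2$ fails throughout this family. The proofs rest on a new maximum principle for a local scaling exponent.

## 1. Introduction

Smoluchowski's equation for measures $N_t$ on $(0,\infty)$ is
$$\frac d{dt}\int f\,dN_t=\frac12\iint K\,\Delta f\;dN_t\,dN_t,\qquad \Delta f(x,y)=f(x+y)-f(x)-f(y).\tag{1}$$
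The discrete equation is the case of measures on the integers. We write $M_p=\int x^p\,dN_t$. For a homogeneous kernel $K$ of degree $\gamma$, the *scaling hypothesis* asserts that solutions approach a universal self-similar form. This should happen as $t\to\infty$ if $\gamma\le1$, and at the gelation time if $\gamma>1$.

### Previous results

**Solvable kernels.** Menon and Pego [20] settled the question for $K=2$, $x+y$ and $xy$. Kovchegov, Otto and Yambartsev [16] solved the cross-multiplicative kernel $i_1j_2+i_2j_1$ and showed that mass loss begins exactly when the second moment blows up. Other bilinear models are treated in [14, 11]. In [11], solutions are shown to converge to the mean-field profile, with exponent $5/2$.

**Non-solvable gelling kernels.** Gelation is known to occur in great generality [15, 8, 1]. Self-similar gelling solutions have been constructed for perturbations of $xy$ [3] and for the diagonal kernel [2]. Classical scaling theory [13, 6] predicts a critical size distribution $x^{-\tau}$ with $\tau=(\gamma+3)/2$. Numerical and perturbative work [19, 3, 7] points instead to an anomalous exponent. We know of no proof of convergence to self-similarity for a gelling kernel of degree $\gamma\in(1,2)$.

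**Non-solvable kernels without gelation.** Profiles exist [10, 9]. They are unique for kernels close to a constant [21] and for $(xy)^{-\alpha}$ [17]. For the sum kernel, Cañizo and Mischler [4] proved uniqueness when $M_\lambda$ is prescribed in addition to the mass and the time scale. Cañizo and Throm [5] proved convergence for small bounded perturbations of the constant kernel. For the diagonal kernel, convergence can fail [18].

### Results

Throughout the paper,
$$0<\lambda<1,\qquad j\in\{0,1\},\qquad K(x,y)=x^\lambda y^j+x^jy^\lambda,\qquad \gamma=\lambda+j .$$
This is the cross-multiplicative form evaluated on the weights $(x^\lambda,x^j)$. The first weight is not additive, so the moment equations do not close. The case $j=1$ is the family mentioned in [16, §2.2]. It describes the random graph process in which a component of size $x$ sends edges to uniformly chosen vertices at rate $x^\lambda$.

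We assume that $N_0\ne0$ and that $M_0+M_{2+j}<\infty$ at time $0$. We use Norris's theorem [22, Theorem 2.1] with $\varphi(x)=\sqrt2(1+x)$. It gives a unique maximal solution $(N_t)_{t<T}$ for which $\int\varphi^2dN_t$ is locally integrable, with $T\ge 1/\int\varphi^2dN_0$. This solution conserves $M_1$, and every other solution agrees with it before $T$. For every solution, $M_0$ and $M_1$ are nonincreasing [22, §2].

Inserting $s(t)^{-\tau}\Phi(x/s(t))$ into (1) leads to the following definition. A *profile* is a measure $\Phi\neq0$ on $(0,\infty)$ with $M_\gamma(\Phi)+M_{1+j}(\Phi)<\infty$ such that, for some $w>0$ and $\tau\in\mathbb R$,
$$w\int\big(xf'-(\tau-1)f\big)\,d\Phi=\frac12\iint K\,\Delta f\,d\Phi\, d\Phi\quad\text{for all } f=x^j(1-e^{-qx}),\ q>0.\tag{2}$$
A *rescaling* of a measure is a dilation combined with multiplication by a positive constant. Each profile has exactly one *normalized* rescaling, meaning that $M_\gamma=M_{1+j}=1$. Put
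$$S(t)=(M_{1+j}/M_\gamma)^{1/(1-\lambda)},$$
and let $\pi_t$ be the law of $x/S(t)$ under the probability measure $x^{1+j}N_t/M_{1+j}$. The constants $A_i\in(0,\infty)$ below depend on $N_0$.

**Theorem 1 (gelation).** *Let $K=x^\lambda y+xy^\lambda$.*

*(a) There is exactly one normalized profile $\Phi$. Its exponent $\tau=\tau(\lambda)$ satisfies $2<\tau<(\gamma+3)/2$.*

*For every $N_0\ne0$ with $M_0+M_3<\infty$, the time $T$ is finite and the following hold.*

*(b) $\pi_t\to x^2\Phi$ weakly as $t\uparrow T$.*

*(c) With $\sigma=\gamma+1-\tau$,*
$$S(t)\sim A_1(T-t)^{-1/\sigma},\qquad M_2(t)\sim A_2(T-t)^{-(3-\tau)/\sigma}.$$

*(d) The limit $N_T$ exists, and $\int_{(x,\infty)} y\,N_T(dy)\sim A_3\,x^{2-\tau}$ as $x\to\infty$.*

*(e) Mass is conserved on $[0,T]$, and every continuation of the solution has $M_1(t)<M_1(0)$ for all $t>T$.*

**Theorem 2 (sum kernel).** *Let $K=x^\lambda+y^\lambda$. There is exactly one normalized profile $\Phi$. There is $\beta=\beta(\lambda)\in(0,\lambda)$ such that, for every $N_0\neq0$ with $M_0+M_2<\infty$, we have $T=\infty$ and, as $t\to\infty$,*
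$$\pi_t\to x\Phi\ \text{ weakly},\qquad S(t)\sim\Big(\frac{1-\lambda}{1-\beta}M_1t\Big)^{\frac1{1-\lambda}},\qquad M_0(t)\sim A_4\,t^{-\frac{1-\beta}{1-\lambda}} .$$

Neither theorem has a smallness assumption. We do not treat heavy-tailed data or other homogeneous kernels.

### Method

We use the desingularized Laplace transform, as in [20]. From it we build a function $m(t,q)$ that is constant in $q$ exactly for profiles (§2). The key fact is that $m$ solves the backward equation of a Markov jump process (§3). Moment bounds (§4) and a barrier argument (§5) then force $m$ to become constant. A comparison argument shows that the constant and the profile are unique (§6).

Applying a maximum principle to a quantity generated by scaling is in the spirit of the Aronson–Bénilan and Li–Yau estimates. Our barrier is an analytic version of Harris's theorem as presented in [12].

## 2. The local exponent

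Write $n=x^jN$ and $\mu_p=\int x^p\,dn=M_{p+j}$. Call $n\ne0$ *admissible* if $\mu_\lambda+\mu_1<\infty$. For $q>0$ define
$$u(q)=\int(1-e^{-qx})\,dn,\quad a(q)=\int x^\lambda e^{-qx}\,dn,\quad \psi(q)=\int_0^qa,\quad \xi(q)=\int_0^qu^j .$$
Primes denote $q$-derivatives. Set
$$F=\frac{\xi}{u^j},\qquad r=\frac{Fu'}u=\frac{d\log u}{d\log\xi},\qquad b=\frac1a,\qquad \ell=\frac b{b'}=\frac a{|a'|}.$$
The **local exponent** is
$$m=\frac{(rb)'}{b'}=r+\ell r' .$$

A rescaling replaces $u(q)$ by $B_1u(B_2q)$, and replaces $r(q)$ and $m(q)$ by $r(B_2q)$ and $m(B_2q)$. The function $u$ is increasing and concave, so $qu'\le u$. The function $a$ decreases to $0$ and is log-convex, so $\ell$ is nondecreasing.

Put $r_0=1/(1+j)$. Differentiation gives
$$F'=1-jr,\qquad r_0-r=u^{-1-j}\int_0^q\xi|u''|,\qquad r'=(1+j)(r_0-r)\frac{u'}u+\frac{Fu''}u.\tag{3}$$
Thus $0<r<r_0$ and $r_0q\le F\le q$. As $q\to0$, we have $r\to r_0$ and $F\sim r_0q$. If $\mu_2<\infty$, then (3) also gives
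$$r'(0+)=-\frac{\mu_2}{(1+j)(2+j)\mu_1}.\tag{4}$$

Let $\nu(h)=\lambda h^{-1-\lambda}/\Gamma(1-\lambda)$ and
$$\mathcal Af(q)=\int_0^\infty\nu(h)\big(f(q+h)-f(q)\big)\,dh .$$
From $\int_0^\infty\nu(h)(1-e^{-hx})\,dh=x^\lambda$ we obtain
$$a=\mathcal Au=\frac1\lambda\int_0^\infty h\nu(h)u'(q+h)\,dh,\qquad |a'|=\int_0^\infty|\nu'(h)|\big(u(q)+hu'(q)-u(q+h)\big)\,dh.\tag{5}$$

For $f=x^j(1-e^{-qx})$, direct computation gives
$$\frac12\iint K\,\Delta f\,dN\,dN=j\psi u'+\big(a-(1-j)\mu_\lambda\big)u.\tag{6}$$

**Lemma 3.** *An admissible $n$ equals $x^j\Phi$ for a profile $\Phi$ if and only if*
$$r=\rho+\kappa a\quad\text{for some constants $\rho$ and $\kappa>0$}.\tag{7}$$
*For $j=1$, the exponents are related by $\rho=(\tau-2)/(\tau-1)$.*

*Proof.* For $j=0$, equation (2) reads $w(r-\tau+1)=a-\mu_\lambda$. This is (7), and letting $q\to0$ gives $\tau=2$.

For $j=1$, it reads $w(qu'+(2-\tau)u)=(\psi u)'$. Integrating from $0$ and dividing by $u$ gives $w(q-(\tau-1)F)=\psi$. Differentiating gives $(\tau-1)(1-r)=1-a/w$. Letting $q\to\infty$ shows that $\tau>1$, so this is (7). All steps are reversible. ∎

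From now on we also call such an $n$ a profile.

**Lemma 4.** *If $\mu_0+\mu_2<\infty$, then $\sup_q|m|\le1+(2\mu_2\ell(1)+C_\lambda\mu_0)/u(1)$.*

*Proof.* By (3), $r_0-r\le\mu_2q^2/(2u)$. For $q\le1$ we therefore have $|r'|\le2\mu_2q/u\le2\mu_2/u(1)$ and $\ell\le\ell(1)$.

For $q\ge1$, put $I_p=\int(qx)^pe^{-qx}dn\le C_p\mu_0$. By (3),
$$\ell|r'|\le \frac{I_\lambda(I_1+I_2)}{I_{1+\lambda}\,u(1)}.$$
Hölder's inequality gives $I_\lambda I_1\le I_0I_{1+\lambda}$ and $I_\lambda I_2\le I_0^{1/(1+\lambda)}I_{1+1/\lambda}^{\lambda/(1+\lambda)}I_{1+\lambda}$. ∎

## 3. The maximum principle

Now let $n_t=x^jN_t$ come from the solution. Positive constants $c,C$ may depend on $\lambda$ and $N_0$.

We first record its regularity. Let $f_R$ equal $x^{2+j}$ on $[0,R]$, continued by its tangent line. For $x\le y$ we have $\Delta f_R\le Cxf_R(y)/y$, and hence $K\Delta f_R\le Cx^\gamma f_R(y)$. Gronwall's lemma, followed by $R\to\infty$, gives
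$$M_{2+j}(t)\le M_{2+j}(0)\exp\Big(C\int_0^t\mu_\lambda\Big).\tag{8}$$
By dominated convergence, (1) holds for bounded $f$ and for $f=x^p$ with $0\le p\le2+j$.

Since $\iint K\,dN_t\,dN_t\le2(M_0+M_1)^2$, the map $t\mapsto N_t$ is Lipschitz in total variation. Hence the moments of order less than $2+j$ are continuous, and $u,a,\xi$ and all their $q$-derivatives are $C^1$ on $[0,T)\times(0,\infty)$. By Lemma 4, $m$ is bounded on $[0,t_1]\times(0,\infty)$ for each $t_1<T$.

Let $D=\partial_t-j\psi\,\partial_q$. By (6), $D\log u=a-(1-j)\mu_\lambda$ and $D\xi=0$. So $D$ is the time derivative at fixed $\xi$, and it commutes with $\xi\partial_\xi=F\partial_q$. Therefore
$$Dr=Fa'.\tag{9}$$

For $z>q$ define
$$G(q,z)=\nu(z-q)u(z)+j\int_z^\infty\nu(y-q)u'(y)\,dy,\qquad \mathcal Gf(q)=\int_q^\infty G(q,z)\big(f(z)-f(q)\big)\,dz .$$
For $y\geq z$ we have $u'(y)\le u(z)/z$. Also $|\nu'(h)|\le2\nu(h)/h$. These give
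$$\nu(z-q)u(z)\le G\le(1+\lambda^{-1})\,\nu(z-q)u(z),\qquad 0\le\partial_qG\le\frac{2G}{z-q}.\tag{10}$$

**Proposition 5.** *The local exponent satisfies $Dm=\mathcal Jm$, where*
$$\mathcal Jf(q)=\int_q^\infty\big[G(q,z)+\ell(q)\,\partial_qG(q,z)\big]\,a(z)\int_q^z\big(f(y)-f(q)\big)b'(y)\,dy\,dz .$$

All the weights in $\mathcal J$ are nonnegative, so $\mathcal J$ is a jump generator.

*Proof.* **Step 1.** We claim that
$$Da=\mathcal Ga+(1+j\lambda)a^2-(1-j)\mu_\lambda a,\qquad Dr=\mathcal Gr+(1+j\lambda)ar-\lambda a.\tag{11}$$
We use $\partial_ta=\mathcal A\partial_tu$ and the product rule
$$\mathcal A(gf)=f\mathcal Ag+\int_0^\infty\nu(h)g(q+h)\big(f(q+h)-f(q)\big)\,dh .$$

Let $j=0$. The product rule reads $\mathcal A(uf)=af+\mathcal Gf$. Taking $f=a$ gives the first identity. Next, differentiate $\mathcal A[u(B\,\cdot)](q)=B^\lambda a(Bq)$ at $B=1$. This yields $\mathcal A(ur)=qa'+\lambda a$, which together with (9) is the second identity.

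Let $j=1$, and let $\Theta$ be smooth with bounded derivative $f$. Apply the product rule to $uf$ and to $u'\Theta$. In the latter, write
$$\Theta(q+h)-\Theta(q)=hf(q)+\int_q^{q+h}\big(f(z)-f(q)\big)\,dz .$$
By (5) and Fubini's theorem,
$$\mathcal A\big((u\Theta)'\big)=\Theta a'+(1+\lambda)af+\mathcal Gf .$$
The choice $\Theta=\psi$ gives the first identity, since $\partial_tu=(u\psi)'$. For $\Theta=F$ we have $(uF)'=u$ and $f=1-r$. Together with (9), this gives the second.

**Step 2.** Put $k=rb$ and
$$\mathcal Lf(q)=b(q)\int_q^\infty G(q,z)a(z)\big(f(z)-f(q)\big)\,dz=b\,\big[\mathcal G(af)-f\,\mathcal Ga\big].$$
Then (11) becomes
$$Dk=\mathcal Lk+(1-j)\mu_\lambda k-\lambda,\qquad Db=\mathcal Lb+(1-j)\mu_\lambda b-(1+j\lambda).\tag{12}$$
Differentiate in $q$, using $D(f')=(Df)'+jaf'$. The constants disappear, and the zeroth-order terms cancel in the quotient $m=k'/b'$. Thus
$$b'\,Dm=(\mathcal Lk)'-m\,(\mathcal Lb)' .$$

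Fix $q_0$ and put $g=k-m(q_0)b$. At $q_0$ the right side equals $(\mathcal Lg)'(q_0)$. Since $g'(q_0)=0$,
$$(\mathcal Lg)'(q_0)=\int_{q_0}^\infty\partial_q\big[b(q)G(q,z)\big]_{q=q_0}\,a(z)\big(g(z)-g(q_0)\big)\,dz .$$
To justify this, split the integral defining $\mathcal Lg$ at $z=q+\eta$. The near part, written in the variable $h=z-q$, has derivative $O(\eta^{1-\lambda})$. The boundary term of the far part is also $O(\eta^{1-\lambda})$, because $g'(q_0)=0$. Now let $\eta\to0$.

Finally, substitute $g(z)-g(q_0)=\int_{q_0}^z(m-m(q_0))\,b'$ and divide by $b'(q_0)$. ∎

## 4. Moment estimates

It is convenient to use a second size scale, $s(t)=\mu_2/\mu_1$. Put $\omega=\dot s/s$.

**Lemma 6.** *If $j=0$, then $T=\infty$ and $\mu_\lambda\asymp(1+t)^{-1}$. If $j=1$, then $T<\infty$ and $\mu_\lambda\asymp(T-t)^{-1}$. In both cases there are $c_*>0$ and $\varepsilon\in(0,\lambda)$ such that, on $[0,T)$:*

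1. *$S\le s\le CS$, $\ \mu_{1+\lambda}\le s\mu_\lambda$, and $c\mu_\lambda\le\omega\le4\mu_\lambda$. In particular $s\uparrow\infty$.*
2. *$n_t\big((c_*s,4s]\big)\ge c\,\mu_\lambda s^{-\lambda}$.*
3. *$\mu_{\lambda-\varepsilon}\le C\mu_\lambda s^{-\varepsilon}$.*

*Proof.* Equation (1) gives
$$\dot\mu_1=2j\mu_\lambda\mu_1,\qquad \dot s=j\mu_\lambda s+(2+j)\mu_{1+\lambda},\qquad \dot\mu_\lambda=\iint H\,x^\gamma y^\gamma\,dN_t\,dN_t,\tag{13}$$
where $H=K\Delta(x^\gamma)/(2x^\gamma y^\gamma)$ is symmetric and homogeneous of degree $0$. For $0<x\le1$,
$$H(x,1)=-\frac{1+x^\lambda}2\Big(1-\frac{(1+x)^\lambda-1}{x^\lambda}\Big)\in(-1,0)\qquad(j=0),$$
$$H(x,1)=\frac{1+x^{1-\lambda}}2\cdot\frac\gamma x\int_0^x\big((1+y)^\lambda-y^\lambda\big)dy\in(0,\gamma)\qquad(j=1).$$
The limits at $x=0$ are $-1/2$ and $\gamma/2$. By compactness there is $\vartheta>0$ with
$$j-1+\vartheta\le H\le j\gamma-\vartheta.\tag{14}$$
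So the derivative of $1/\mu_\lambda$ lies in $[\vartheta,1]$ if $j=0$, and in $[-\gamma,-\vartheta]$ if $j=1$. By (8) and local existence, $T<\infty$ forces $\int_0^T\mu_\lambda=\infty$. The claims about $T$ and $\mu_\lambda$ follow.

*Proof of 1.* Under the probability measure $xn/\mu_1$, the numbers $S$ and $s$ are the power means of orders $\lambda-1$ and $1$. Hence $\Lambda:=(s/S)^{1-\lambda}\ge1$ and $S^\lambda\le\mu_{1+\lambda}/\mu_1\le s^\lambda$. The latter inequalities say that
$$\mu_\lambda S/s\le\mu_{1+\lambda}/s\le\mu_\lambda/\Lambda .$$
Since $\Lambda=s^{1-\lambda}\mu_\lambda/\mu_1$, equations (13) and (14) give
$$\dot\Lambda/\Lambda\le\mu_\lambda\big[(1-\lambda)(j+3/\Lambda)+j\gamma-\vartheta-2j\big]\le\mu_\lambda(3/\Lambda-\vartheta).$$
Thus $\Lambda$ is bounded, and assertion 1 follows from (13).

*Proof of 2.* Apply Markov's inequality to $x$ and to $x^{\lambda-1}$. For small $c_*$, it shows that $xn/\mu_1$ gives mass at least $1/2$ to $(c_*s,4s]$. Now use $\mu_1=\mu_\lambda s^{1-\lambda}/\Lambda$.

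*Proof of 3.* Fix $X>0$ and put $P=\int_{x\le X}x^\gamma dN_t$ and $Q=\mu_\lambda-P$. A merger of sizes $x\le X<y$ changes $P$ by $-x^\gamma$ and $Q$ by $(x+y)^\gamma-y^\gamma$. For such a pair,
$$-Kx^\gamma\le(j-1)x^\gamma y^\gamma,\qquad K\big((x+y)^\gamma-y^\gamma\big)\ge j\gamma\, x^\gamma y^\gamma .$$
A merger with $x,y\le X$ changes $P$ by at most $\Delta(x^\gamma)$ and does not decrease $Q$. A merger with $x,y>X$ changes only $Q$, by $\Delta(x^\gamma)$. Using (14),
$$\dot P\le(j\gamma-\vartheta)P^2+(j-1)PQ,\qquad \dot Q\ge j\gamma PQ+(j-1+\vartheta)Q^2 .$$
Hence, once $Q>0$,
$$\frac d{dt}\frac PQ\le-\vartheta\mu_\lambda\frac PQ\le-\frac\vartheta4\,\omega\,\frac PQ .$$

Suppose that $c_*s(0)\le X\le c_*s(t)$. Start at the time $t_0$ with $c_*s(t_0)=X$, when $P/Q\le C$ by assertion 2. This gives $P(t)/\mu_\lambda(t)\le C(X/s(t))^{\vartheta/4}$.

If $X<c_*s(0)$, start at time $0$, when $P\le X^\lambda\mu_0$ and $Q\ge c$. This gives $P(t)/\mu_\lambda(t)\le CX^\lambda s(t)^{-\vartheta/4}$.

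With $2\varepsilon=\min(\lambda,\vartheta/4)$, we conclude that $P/\mu_\lambda\le C(X/s)^{2\varepsilon}$ for all $X>0$. Integrating $x^{-\varepsilon}$ against this distribution function gives assertion 3. ∎

## 5. The local exponent becomes constant

Put $\mathcal B=j\psi\,\partial_q+\mathcal J$, so that $\partial_tm=\mathcal Bm$. Let $V(q)=q^\varepsilon$. Given $L>0$, write $\langle f\rangle$ for the mean of $f$ over $[L/s,2L/s]$.

**Lemma 7.** *(i) There is $C_1$ such that $\mathcal GV$ and $\mathcal BV$ are at most $C_1\omega s^{-\varepsilon}$, for all $t$ and $q$.*

*(ii) Let $f$ be smooth, with $f(q)=0$ and $0\le f\le C(1+V)$ on $[q,\infty)$. Then $\mathcal Bf(q)\ge0$. If also $q\le L/s$, then $\mathcal Bf(q)\ge c_L\,\omega\langle f\rangle$, where $c_L>0$ does not depend on $t$, $q$ or $f$.*

*Proof.* (i) Write $h=z-q$. By convexity of $a$,
$$a(z)\int_q^zb'=1-\frac{a(z)}{a(q)}\le\min\Big(1,\frac h{\ell(q)}\Big).\tag{15}$$
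Since $V$ is increasing, (10) and (15) give $\mathcal JV\le3\,\mathcal GV$.

Next, $z^\varepsilon-q^\varepsilon\le hz^{\varepsilon-1}$ and $z^{\varepsilon-1}(1-e^{-zx})\le\min(h^{\varepsilon-1},x^{1-\varepsilon})$. So
$$\mathcal GV\le C\int\!\!\int_0^\infty h^{-\lambda}\min(h^{\varepsilon-1},x^{1-\varepsilon})\,dh\,n(dx)=C\mu_{\lambda-\varepsilon}.$$
Also $\psi V'\le q^{\varepsilon-1}\int x^{\lambda-1}(1-e^{-qx})\,dn\le\mu_{\lambda-\varepsilon}$. Now apply Lemma 6.

(ii) We have $f'(q)\ge0$, and the integrand of $\mathcal Jf(q)$ is nonnegative. If $q\le L/s$, keep only $y\in[L/s,2L/s]$ and $z\in[2L/s,3L/s]$. There Lemma 6 gives
$$u(z)\ge c\mu_\lambda s^{-\lambda},\qquad a(z)\ge c\mu_\lambda,\qquad |a'(y)|\ge cs\mu_\lambda,$$
with $c$ depending on $L$. Hence $G\ge cs\mu_\lambda$ and $a(z)b'(y)\ge cs$. Integrating proves the bound. ∎

**Proposition 8.** *There are $\rho\in\mathbb R$ and $\delta>0$ such that, for all $t<T$,*
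$$|m(t,q)-\rho|\le Cs^{-\delta}\big(1+(qs)^\varepsilon\big)\qquad(q>0),\tag{16}$$
$$\Big|r(t,q)-\rho-(r_0-\rho)\frac{a(t,q)}{\mu_\lambda(t)}\Big|\le C\Big(q+\frac1s\Big)^\delta\qquad\big(0<q\le 1/s(0)\big).\tag{17}$$

*Proof.* Choose $L$ with $\varepsilon L^\varepsilon>16C_1$. Then choose $\eta\in(0,1)$ so small that
$$\eta(2L)^\varepsilon\le1,\qquad \delta:=C_1\eta\le\min(\varepsilon/2,\;c_L/3).$$
Let $E(t)=E_0s(t)^{-\delta}$, with $E(0)>\sup_q|m(0,q)|$. Define $A(t)$ by
$$\dot A=3\delta\omega\,(\langle m\rangle-A),\qquad A(0)=0 .$$
We claim that both functions
$$f_\pm=E\big(1+\eta(qs)^\varepsilon\big)\pm(A-m)$$
remain positive.

Fix $t_1<T$ and $0<q_1\le L/s(t_1)$, and work on $[0,t_1]\times[q_1,\infty)$. There $f_\pm\to\infty$ as $q\to\infty$, uniformly in $t$. If the claim fails on this set, there is a first time $t>0$ at which one of the two functions vanishes at some point $q$. The two cases are symmetric, so suppose it is $f_+$. Then $\partial_tf_+(t,q)\le0$.

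At this time $f_\pm\ge0$ on $[q_1,\infty)$. Hence $|\langle m\rangle-A|\le2E$ and $|\dot A|\le6\delta\omega E$. By Lemma 7(i), $-\partial_tm=-\mathcal Bm\ge\mathcal Bf_+-\delta\omega E$. Therefore
$$\partial_tf_+\ge-2\delta\omega E+\frac\varepsilon2\,\eta\,\omega E\,(qs)^\varepsilon+\dot A+\mathcal Bf_+ .$$

- If $qs>L$, the second term exceeds $8\delta\omega E$, and $\mathcal Bf_+\ge0$. So $\partial_tf_+>0$.
- If $qs\le L$, Lemma 7(ii) gives $\mathcal Bf_+\ge3\delta\omega\langle f_+\rangle\ge3\delta\omega E-\dot A$. So $\partial_tf_+\ge\delta\omega E>0$.

Both cases are contradictions. Since $t_1<T$ is arbitrary and $q_1$ can be arbitrarily small, the claim holds.

It follows that $|\dot A|\le6\delta\omega E=-6\dot E$ at all times. So $A$ has a limit $\rho$ at $T$, and $|A-\rho|\le6E$. Thus $|m-\rho|\le7E(1+(qs)^\varepsilon)$, which is (16).

Next fix $t_0<T$ and consider, for $t\ge t_0$,
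$$g_\pm=8E(t_0)\Big[1+s(t_0)^\varepsilon\Big(q^\varepsilon+2C_1\int_{t_0}^t\omega s^{-\varepsilon}\Big)\Big]\pm(\rho-m).$$
These functions are positive at $t_0$ and satisfy $\partial_tg_\pm>\mathcal Bg_\pm$. By the same first-contact argument they remain positive. The time integral is at most $s(t_0)^{-\varepsilon}/\varepsilon$. Given $t$ and $q\le1/s(0)$, choose $t_0$ with $s(t_0)=\min(s(t),1/q)$. We obtain
$$|m(t,q)-\rho|\le C\big(q+1/s(t)\big)^\delta .$$
Integrate $\big((r-\rho)b\big)'=(m-\rho)b'$ over $(0,q)$ and divide by $b(q)$. This gives (17). ∎

## 6. Uniqueness of the profile and the anomalous exponent

In this section constants may depend on the profile.

**Lemma 9.** *Let $n$ satisfy (7), and put $\beta=\rho/(1-j\rho)$. Then $0<\beta<\lambda$ and $\mu_2<\infty$. Moreover $\int_1^\infty (a/F)\,dq<\infty$, and $u/\xi^\rho$ has a limit in $(0,\infty)$ as $q\to\infty$.*

*Proof.* The function $r$ decreases to $\rho\in[0,r_0)$. By (3), $F\le(1-j\rho)q$, with asymptotic equality at infinity. So $qu'/u=rq/F$ is at least $\beta$ and tends to $\beta$. Since $\int_0^\infty\nu u=\mu_\lambda<\infty$, we must have $\beta<\lambda$.

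For $\beta<\beta_1<\lambda$ we get $u'=O(q^{\beta_1-1})$, and then $a=O(q^{\beta_1-\lambda})$ by (5). Hence $(\log(u/\xi^\rho))'=\kappa a/F$ is integrable at infinity.

Suppose that $\rho=0$. Then $u$ is bounded, so $Z(q)=\int e^{-qx}dn$ is finite and tends to $0$. By (7) and Hölder's inequality,
$$q|Z'|=qu'\le Ca\le CZ^{1-\lambda}|Z'|^\lambda .$$
So $|Z'|/Z\le Cq^{-1/(1-\lambda)}$, which is integrable at infinity. This contradicts $Z\to0$. Thus $\beta>0$.

It remains to bound $\mu_2$. We have $(\log(F/u))'=(1+j)(r_0-r)/F$ and $r_0-r=\kappa(a(0)-a)$. Therefore
$$c\int x\min(1,qx)\,dn\le1-\frac u{\mu_1q}\le\log\frac{\mu_1F}{r_0u}\le C\int_0^q\frac{a(0)-a(z)}z\,dz\le C\int x^\lambda\log(1+qx)\,dn .$$
For $x\ge R$ and $q\le1/R$, the last integrand is at most $CR^{\lambda-1}x\min(1,qx)$. For large $R$, this part is absorbed into the left side. The part $x<R$ is at most $CqR^\lambda\mu_1$. Divide by $q$ and let $q\to0$. ∎

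**Lemma 10 (comparison).** *Let $n_2$ be a profile with constant $\rho$. Let $n_1$ be admissible, with finite second moment and $r_1'<0$ on $(0,\infty)$. Then $\rho\le\sup_qm_1(q)$.*

*Proof.* Suppose that $m_1\le\rho_1<\rho$. Then $(r_1-\rho_1)b_1$ is nonincreasing and $b_1\to\infty$, so $r_1(\infty)\le\rho_1$.

Regard
$$W_i=-\frac{dr_i}{d\log\xi_i}=-F_ir_i'=(r_i-m_i)\frac{F_i}{\ell_i}\tag{18}$$
as a function of the value $r=r_i$. This function is invariant under rescaling. The function $W_1$ is positive and continuous on $[\rho,r_0)$. On the other hand, $W_2\le\kappa q|a_2'|\to0$ as $r\downarrow\rho$. So $W_1\ge W_2$ near $\rho$.

Assume that $W_1\ge W_2$ on $(\rho,r_*]$, where $r_*<r_0$. Rescale each measure so that $u_i=\xi_i=1$ at the point $q_i$ where $r_i=r_*$. Then $F_i(q_i)=1$ and $u_i'(q_i)=r_*$.

Since $\log\xi_i=\int_{r_i}^{r_*}dr/W_i$, we have $r_1\le r_2$ as functions of $\xi\ge1$. Hence also $u_1\le u_2$ as functions of $\xi\geq1$. Since $d\xi/dq=u^j$, it follows that $\xi_1(q_1+h)\le\xi_2(q_2+h)$. As $u$ increases with $\xi$,
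$$u_1(q_1+h)\le u_2(q_2+h)\qquad(h\ge0).$$
The two sides have the same value and the same derivative at $h=0$. By (5),
$$a_1(q_1)\le a_2(q_2),\qquad |a_1'(q_1)|\ge|a_2'(q_2)| .$$
So $\ell_1(q_1)\le\ell_2(q_2)$. Since $m_2\equiv\rho$, (18) gives
$$\frac{W_1(r_*)}{W_2(r_*)}\ge\frac{r_*-\rho_1}{r_*-\rho}\ge\frac{r_0-\rho_1}{r_0-\rho}>1 .$$
By continuity, this bound extends to every $r_*\in(\rho,r_0)$.

Both measures have finite second moment. By (4) and $F\sim r_0q$, we therefore have $W_i(r)\sim r_0(r_0-r)$ as $r\uparrow r_0$. So $W_1/W_2\to1$, a contradiction. ∎

**Proposition 11.** *Any two profiles are rescalings of each other.*

*Proof.* By Lemma 9, Lemma 10 applies in both directions. So the two profiles have the same $\rho$. For $j=0$ the remaining step is essentially the result of [4]; the following argument covers both cases.

A rescaling divides $\kappa$ by $B_1B_2^\lambda$ and multiplies $\lim u/\xi^\rho$ by $(B_1B_2^\beta)^{1-j\rho}$. Since $\beta\ne\lambda$, we can make both quantities equal to $1$ for both profiles. Regard $u,r,a$ as functions of $\xi$. By (7) and (5),
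$$r=\rho+a,\qquad \log u(\xi)=\rho\log\xi-\int_\xi^\infty a(\zeta)\frac{d\zeta}\zeta,$$
$$a(\xi)=\frac1{\Gamma(1-\lambda)}\int_\xi^\infty\Big(\int_\xi^\zeta u^{-j}\Big)^{-\lambda}u(\zeta)\,r(\zeta)\,\frac{d\zeta}\zeta .$$

Let $d=\sup_{\xi\ge\xi_0}|\log(u_1/u_2)|+\sup_{\xi\ge\xi_0}|\log(r_1/r_2)|$, which is finite. On $[\xi_0,\infty)$, the last formula gives $|\log(a_1/a_2)|\le2d$, and so $|a_1-a_2|\le2d(a_1+a_2)$. The first two formulas then give
$$d\le2d\Big[\int_{\xi_0}^\infty(a_1+a_2)\frac{d\zeta}\zeta+\frac{(a_1+a_2)(\xi_0)}\rho\Big].$$
The bracket tends to $0$ as $\xi_0\to\infty$, so $d=0$ for large $\xi_0$.

By real analyticity, $u_1=u_2$ for all $\xi>0$. Since $q=\int_0^\xi u^{-j}$, they also agree as functions of $q$. Uniqueness of Laplace transforms gives $n_1=n_2$. ∎

**Proposition 12.** *For $j=1$, every profile has $\beta<\lambda/2$.*

*Proof.* Let $\alpha=\lambda/2-\eta$, with $\eta>0$ small. We apply Lemma 10 to
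$$n_1=\frac\alpha{\Gamma(1-\alpha)}x^{-1-\alpha}e^{-x}dx .$$
For this measure, $u=(1+q)^\alpha-1$ and $\ell=(1+q)/(\lambda-\alpha)$. With $Y=(1+q)^{-\alpha}\in(0,1)$, one computes
$$r=\frac{\xi u'}{u^2}=\frac\alpha{1+\alpha}\big(1+Yg(Y)\big),\qquad g(Y)=\frac{1-\alpha-Y+\alpha Y^{1/\alpha}}{(1-Y)^2}.$$
Taylor's formula at $Y=1$ gives
$$g(Y)=\Big(\frac1\alpha-1\Big)\int_0^1(1-v)(1-v+vY)^{1/\alpha-2}\,dv .$$
Since $1/\alpha\ge2/\lambda>2$, we have $0<g\le C$ and $dg/dY\ge c>0$, uniformly in $Y$ and in small $\eta$. In particular $r'<0$.

Since $\ell\,\partial_q=-\frac{\alpha}{\lambda-\alpha}Y\partial_Y$, we get
$$m=\frac\alpha{1+\alpha}\Big[1+\frac{2\eta}{\lambda-\alpha}Yg-\frac\alpha{\lambda-\alpha}Y^2\frac{dg}{dY}\Big]\le\frac\alpha{1+\alpha}\big[1+C\eta Y-cY^2\big]\le\frac\alpha{1+\alpha}+C\eta^2 .$$
Also $\frac\alpha{1+\alpha}\le\frac{\lambda/2}{1+\lambda/2}-\frac\eta4$. For small $\eta$, Lemma 10 therefore gives
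$$\frac\beta{1+\beta}=\rho<\frac{\lambda/2}{1+\lambda/2}.\qquad∎$$

## 7. Proofs of Theorems 1 and 2

### Existence of the profile and convergence

By the definition of $S$ and by Lemma 6,
$$\int x^{\lambda-1}d\pi_t=1,\qquad \int\big(x+x^{\lambda-1-\varepsilon}\big)\,d\pi_t\le C .$$
So $(\pi_t)$ is tight on $(0,\infty)$, and $x^{\lambda-1}$ is uniformly integrable. Let $\pi$ be a limit along a sequence $t\uparrow T$. Then $x^{-1}\pi$ is admissible, with $\mu_\lambda=\mu_1=1$. Along this sequence, the functions $u,u',\xi,a$ of $x^{-1}\pi_t$ converge pointwise to those of $x^{-1}\pi$.

The measure $x^{-1}\pi_t$ is a rescaling of $n_t$. Apply (17) at the point $q/S(t)$ and pass to the limit. We find that $x^{-1}\pi$ satisfies
$$r=\rho+(r_0-\rho)a .$$
Since $r<r_0$ and $a<1$ for $q>0$, we have $r_0-\rho>0$. By Lemma 3, $\Phi=x^{-1-j}\pi$ is a normalized profile.

By Proposition 11 it is the only one. Hence $\pi_t\to x^{1+j}\Phi$, and $\rho$ does not depend on $N_0$. For $j=1$, Lemma 3 gives $\tau=2+\beta$. By Lemma 9 and Proposition 12,
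$$2<\tau<2+\lambda/2=(\gamma+3)/2 .$$
This proves Theorem 1(a) and (b), and the uniqueness and convergence claims of Theorem 2.

### Power laws in time

Put $g=(r-\rho)b$, so that $g'=(m-\rho)b'$. By (12),
$$Dg=\mathcal Lg+(1-j)\mu_\lambda g+(1+j\lambda)\rho-\lambda.\tag{19}$$
We have $1/\ell(q)\le\mu_{1+\lambda}/\mu_\lambda\le s$. For $q\le1/s$ and $z>q$, (15) and (16) give
$$a(z)|g(z)-g(q)|\le Cs^{-\delta}\big(1+(zs)^\varepsilon\big)\min\big(1,(z-q)s\big)\le Cs^{\varepsilon-\delta}(z^\varepsilon-q^\varepsilon).$$
For the last step, treat $zs\le2$ and $zs>2$ separately. Lemma 7(i) now yields $|\mathcal Lg(q)|\le Cs^{-\delta}\mu_\lambda b(q)$.

Integrate (19) over a compact time interval and let $q\downarrow0$. Uniformly on that interval, $g\to(r_0-\rho)/\mu_\lambda$ and $\psi g'\to0$. We obtain
$$\frac d{dt}\frac1{\mu_\lambda}=1-j+\frac{(1+j\lambda)\rho-\lambda}{r_0-\rho}+O(s^{-\delta}).$$
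By Lemma 6, for some $\delta_1\in(0,1)$, the error is $O(t^{-\delta_1})$ if $j=0$ and $O((T-t)^{\delta_1})$ if $j=1$.

For $j=0$ we conclude that
$$M_\lambda=\frac{1-\beta}{(1-\lambda)\,t}\big(1+O(t^{-\delta_1})\big).$$
Together with $\dot M_0=-M_\lambda M_0$ and the definition of $S$, this completes the proof of Theorem 2.

For $j=1$ we conclude that
$$M_\gamma=\frac{1-\beta}{2(\lambda-\beta)(T-t)}\big(1+O((T-t)^{\delta_1})\big).$$
Here $\lambda-\beta=\sigma$ and $1-\beta=3-\tau$. Together with $\dot M_2=2M_\gamma M_2$, this gives Theorem 1(c).

### The critical distribution

From now on $j=1$. By the Lipschitz bound of §3, $N_t$ converges in total variation to a measure $N_T$. For fixed $q>0$,
$$u(t,q)\uparrow u_T(q):=M_1(0)-\int xe^{-qx}dN_T,$$
and $u'$ and $\xi$ converge as well. Meanwhile $a(t,q)$ stays bounded and $\mu_\lambda\to\infty$. So (17) gives $r_T(q)=\rho+O(q^\delta)$ as $q\to0$.

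Since $0<F_T\le q$ and $F_T'=1-r_T$, it follows that
$$qu_T'/u_T=qr_T/F_T=\beta+O(q^\delta).$$
Thus $u_T(q)\sim A_5q^\beta$ with $0<A_5<\infty$. In particular $u_T(0+)=0$, so $N_T$ has full mass.

Consequently $u_T(q)/q$ is the Laplace transform of the monotone function $x\mapsto\int_{(x,\infty)}y\,dN_T$. By Karamata's Tauberian theorem and the monotone density theorem, this function is asymptotic to $A_5x^{-\beta}/\Gamma(1-\beta)$. This is Theorem 1(d).

### Immediate loss of mass

We use a localized gelation estimate, in the spirit of [8]. Suppose that a continuation conserves mass on $[T,T']$, with $T'>T$. Testing (1) with $f=qx-1+e^{-qx}$ gives $\partial_t\xi=\psi u$ on that interval. Since $e^y-1\ge y^{2-\lambda}$, we have $\psi\ge q^{2-\lambda}u'$.

For small $q_0$ put
$$Z(t)=\int_0^{q_0}\xi\,q^{\lambda/2-2}\,dq\le\int_0^{q_0}u\,q^{\lambda/2-1}\,dq .$$
This is bounded, because $u\le M_1$. By Fubini's theorem and the Cauchy–Schwarz inequality,
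$$\dot Z\ge\int_0^{q_0}uu'q^{-\lambda/2}dq\ge\frac\lambda4\int_0^{q_0}u^2q^{-1-\lambda/2}dq\ge c\,q_0^{-3\lambda/2}Z^2 .$$
Moreover $Z(T)\ge cq_0^{\beta+\lambda/2}$. Since $Z$ stays finite on $[T,T']$, we must have
$$T'-T\le Cq_0^{\lambda-\beta}.$$
Letting $q_0\to0$ gives a contradiction. As $M_1$ is nonincreasing, Theorem 1(e) follows. ∎
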